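\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,total={6in,23.7cm}]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\bx{\pmb x}
\newcommand\bv{\pmb v}
\newcommand\bw{\pmb w}
\newcommand\bb{\pmb b}
\newcommand\bE{\pmb E}
\newcommand\X{\mathcal{X}}
\newcommand\Y{\mathcal{Y}}
\newcommand\Z{\mathcal{Z}}

\begin{document}

\title[Solitary BGK waves]{Instability of all standing solitary BGK waves\\ in a Maxwellian plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Planar solitary Bernstein--Greene--Kruskal (BGK) waves of the Vlasov--Poisson system, at rest relative to the surrounding plasma, are known to be unstable when that plasma is itself unstable. We prove that over a Maxwellian background every such wave is unstable, whatever its amplitude and the energy distribution of its trapped particles. With mobile ions, there is a growing mode already in one dimension. With fixed ions, the wave is an electron hole, and it has a growing mode at every sufficiently small transverse wave number. The growth rate exceeds the wave number times the transverse thermal speed. This second result holds for any background without purely growing plane waves. For smooth waves, we also prove nonlinear instability modulo translations.
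\end{abstract}

\maketitle

\section{Introduction}

We consider the Vlasov--Poisson system
\begin{equation}\label{VP}
\begin{aligned}
&\partial_t f_s+\bv\cdot\nabla_{\bx} f_s-q_s\nabla\Phi\cdot\nabla_{\bv} f_s=0,\\
&-\Delta\Phi=\rho_0+\sum_s q_s\int f_s\,d\bv,
\end{aligned}
\end{equation}
where $\bx=(x,\pmb y)$ and $\bv=(v,\bw)$ belong to $\R\times\R^{d-1}$, with $d\in\{1,2,3\}$. The index $s$ runs over finitely many species, $f_s\ge0$ is a mass density in phase space, $q_s\neq0$ is a charge-to-mass ratio, and $\rho_0$ is a constant. The two standard models are the following.
\begin{enumerate}
\item \emph{Mobile ions}: two species, with $q_-<0<q_+$ and $\rho_0=0$.
\item \emph{Fixed ions}: one species, with $q=-1$ and $\rho_0=1$.
\end{enumerate}
Our subject is the stability of the stationary solutions
\begin{equation}\label{BGK}
F_s=\mu_s(H_s)\,g_s(\bw),\qquad H_s=\tfrac12v^2+q_s\phi(x),\qquad \Phi=\phi(x),
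\end{equation}
which go back to Bernstein, Greene and Kruskal \cite{BGK}. Such a wave is \emph{solitary} if $\phi$ vanishes at infinity. With fixed ions and $\phi>0$, it is called an \emph{electron hole}. Holes are observed in space and in laboratory plasmas, see the reviews \cite{Sch,H24}.

The rigorous stability theory mostly concerns periodic waves. Guo and Strauss \cite{GS95} proved instability of small waves close to an unstable homogeneous state. Lin \cite{L01,L05} proved instability of waves of arbitrary amplitude under perturbations of twice the period. Guo and Lin \cite{GL} constructed waves which are linearly stable under perturbations of the same period. Solitary waves were treated in \cite{GS98}, for the relativistic system, assuming that the state at infinity is unstable in the sense of Penrose. To our knowledge, the case of a stable state at infinity, in particular a Maxwellian one, has remained open.

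Physicists have predicted the answer. Simulations have long shown that electron holes break up in more than one dimension unless a sufficiently strong magnetic field is present \cite{MN,MRCE}. Hutchinson \cite{H18a,H18b} explained this by a momentum balance, in which the perturbation is taken to be a rigid shift of the potential, and computed growth rates. Reflection of particles is likewise expected to make a hole accelerate \cite{Dup,H21}.

We prove both instabilities, with no approximation of the eigenfunction and no restriction on the amplitude, see Theorems \ref{thm:refl}--\ref{thm:nonlin} and Corollary \ref{cor}. The limits of these results are stated in Remark \ref{rem:scope}.

We use the scheme by which Cygan, Marciniak-Czochra, Karch and Suzuki \cite{CMKS} extended the theorem of Casten--Holland \cite{CH} and Matano \cite{Mat} to reaction-diffusion-ODE systems. One eliminates the components governed by ordinary differential equations and obtains a scalar self-adjoint operator depending on the growth rate $\lambda$. One tests this operator on the derivative of the steady state, and finds a real eigenvalue by continuity in $\lambda$. Here the ordinary differential equations are those along particle trajectories. The corresponding reduction for the Vlasov equation appears in \cite{LS}, and it was combined with a continuity argument in \cite{L01}.

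The strict sign needed in this scheme comes from the boundary condition in \cite{CMKS}, and from doubling the period in \cite{L01}. Neither is available for a solitary wave. Moreover, the eliminated operator is not invertible at $\lambda=0$, which corresponds to the degenerate case left out in \cite{CMKS}. We obtain the sign from an expansion at small growth rates and small transverse wave numbers $k$, as is customary for solitons since \cite{ZR}. For electron holes, two observations make this work for every profile. The only term of unknown sign vanishes when $\lambda/k$ equals the transverse thermal speed. The remaining terms have a sign by a pointwise identity, proved in Lemma~\ref{lem:key}.

The results are stated in Section \ref{sec:main}. Section \ref{sec:exist} contains a construction of solitary waves and the identity just mentioned. The linearised system is reduced to a scalar problem in Section \ref{sec:lin}, and growing modes are obtained in Section \ref{sec:inst}. Nonlinear instability is proved in the Appendix.

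\subsection*{Notation}
Vectors are printed in bold. Integrals without limits are taken over the whole space, and $\iint$ denotes integration with respect to $dx\,dv$. We put $\langle\bv\rangle=(1+|\bv|^2)^{1/2}$ and $m(H)=(1+|H|)^{-2}$. The index $s$ is often omitted. If $d=1$, then $\pmb y$, $\bw$ and $g_s$ are absent, and $k=0$. The letters $c$ and $C$ stand for positive constants whose values may change.

\section{Main results}\label{sec:main}

\begin{defi}\label{def:wave}
A \emph{solitary wave} is a solution of system \eqref{VP} of the form \eqref{BGK} such that
\begin{itemize}
\item $\mu_s\ge0$ is continuous on $\R$, of class $C^1$ on $\R\setminus\{0\}$, and $\mu_s+|\mu_s'|\le Cm$,
\item $g_s\ge0$ is an even Schwartz function with $\int g_s\,d\bw=1$,
\item $\phi\in C^2(\R)\cap L^1(\R)$, $\phi\not\equiv0$, and $\phi(x)\to0$ as $|x|\to\infty$.
\end{itemize}
The wave is \emph{smooth} if all $\mu_s$ are Schwartz functions. Its \emph{background} is the state $F_s^\infty=\mu_s(v^2/2)g_s(\bw)$. The background is \emph{Maxwellian} if each $F_s^\infty$ is a positive centred Gaussian.
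\end{defi}

The background does not prescribe $\mu_s(H)$ for $H<0$, that is, the distribution of trapped particles. We allow a jump of $\mu_s'$ at $H=0$ in order to include the standing holes of Schamel \cite{Sch}. Smooth waves exist as well, by a variant of the classical construction.

\begin{prop}\label{prop:exist}
In both standard models, every neutral Maxwellian state is the background of a smooth solitary wave. With fixed ions, the amplitude can be arbitrarily large.
\end{prop}

The linearisation of system \eqref{VP} at a solitary wave reads
\begin{equation}\label{lin}
\begin{aligned}
&\partial_t h_s+\bv\cdot\nabla_{\bx} h_s-q_s\phi'\partial_vh_s=q_s\nabla\psi\cdot\nabla_{\bv}F_s,\\
&-\Delta\psi=\sum_sq_s\int h_s\,d\bv .
\end{aligned}
\end{equation}

\begin{defi}\label{def:mode}
A \emph{growing mode} with wave number $k\ge0$ and rate $\lambda>0$ is a solution of \eqref{lin}, in the sense of distributions, of the form
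\[
h_s=e^{\lambda t+iky_1}\hat h_s(x,\bv),\qquad \psi=e^{\lambda t+iky_1}\chi(x),
\]
where $\hat h_s\in L^2\cap L^\infty$, both $\chi'$ and $k\chi$ belong to $W^{1,2}(\R)$, and $\chi'\not\equiv0$.
\end{defi}

The dielectric function of the background is
\begin{equation}\label{diel}
\varepsilon(\lambda,\xi,k)=1+\sum_sq_s^2\int\frac{F_s^\infty(\bv)}{(\lambda+i\xi v+ikw_1)^2}\,d\bv .
\end{equation}
It is real, because $F_s^\infty$ is even. We use the condition
\begin{equation}\label{S}
\varepsilon(\lambda,\xi,k)\neq0\qquad\text{for all }\lambda>0\text{ and }\xi\in\R .
\end{equation}

\begin{rem}\label{rem:S}
Condition \eqref{S} only says that the background itself has no purely growing plane wave with transverse wave number $k$. It holds for every $k$ if the background is Maxwellian. Indeed, the integral in \eqref{diel} equals
\[
\int_0^\infty\tau e^{-\lambda\tau}\int F_s^\infty\cos\big(\tau(\xi v+kw_1)\big)\,d\bv\,d\tau,
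\]
and a Gaussian has a positive Fourier transform.
\end{rem}

The first theorem concerns waves which reflect particles. The species $s$ is reflected at the energies $0<H<b_s$, where $b_s=\sup_x q_s\phi(x)\ge0$.

\begin{theorem}\label{thm:refl}
Let $d\ge1$. Consider a solitary wave which satisfies \eqref{S} for $k=0$ and
\begin{equation}\label{drag}
\sum_s\int_0^{b_s}H\mu_s'(H)\,dH<0 .
\end{equation}
Then there is a growing mode with wave number $k=0$.
\end{theorem}

An electron hole reflects no particles. In this case we need no sign condition on $\mu'$.

\begin{theorem}\label{thm:hole}
Let $d\ge2$. Consider a solitary wave with fixed ions and $\phi>0$ which satisfies \eqref{S} for all small $k>0$. Put $\theta=\int w_1^2\,g\,d\bw$. Then there is $k_0>0$ such that, for every $k\in(0,k_0)$, there is a growing mode with wave number $k$ and rate
\[
\lambda>k\sqrt\theta .
\]
\end{theorem}

For the nonlinear problem, let $\Omega=\R\times(\R/\ell\mathbb Z)^{d-1}$. We denote by $\X$ the space of families $h=(h_s)$ such that $\langle\bv\rangle^4h_s\in L^4(\Omega\times\R^d)$ and $\sum_sq_s\int h_s\,d\bv=\operatorname{div}\bE$ for a curl-free field $\bE=\bE[h]\in L^4(\Omega)$. This field is unique, and we set
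\[
\|h\|_{\X}=\sum_s\|\langle\bv\rangle^4h_s\|_{L^4}+\|\bE[h]\|_{L^4}.
\]

\begin{theorem}\label{thm:nonlin}
Suppose that a smooth solitary wave has a growing mode with wave number $k$, and that $k\ell\in2\pi\mathbb Z$. Then there exist $\epsilon_0>0$, a field $\bb\in W^{1,4}(\Omega)^d$, positive numbers $\delta_n\to0$ and times $t_n\le C|\log\delta_n|$ with the following property. The solution $f^n$ of system \eqref{VP} on $\Omega$ with the initial datum
\begin{equation}\label{kick}
f_s^n(0,\bx,\bv)=F_s\big(x,\bv-\delta_nq_s\bb(\bx)\big)
\end{equation}
exists on $[0,t_n]$ and satisfies
\[
\inf_{\sigma\in\R}\big\|f^n(t_n)-F(\cdot+\sigma,\cdot)\big\|_{\X}\ge\epsilon_0 .
\]
\end{theorem}

The data \eqref{kick} are nonnegative rearrangements of the wave, and they converge to it in $\X$.

\begin{cor}\label{cor}
Every solitary wave with a Maxwellian background has a growing mode: for $d\ge1$ if the ions are mobile, and for $d\ge2$ if they are fixed. If the wave is smooth, it is nonlinearly unstable in the sense of Theorem \ref{thm:nonlin}, for every $\ell$ in the first case and for every sufficiently large $\ell$ in the second.
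\end{cor}

\begin{rem}\label{rem:scope}
The form \eqref{BGK} is used in two ways. First, $F_s$ is even in $v$, so the wave is at rest relative to the background. This makes the reduced problem self-adjoint. Second, the distribution of $\bw$ does not depend on the energy $H_s$. We do not treat waves which drift through the background, transverse temperatures which depend on $H_s$, or magnetic fields. Theorem \ref{thm:hole} makes no claim about one-dimensional perturbations of electron holes.
\end{rem}

\section{Existence and structure of solitary waves}\label{sec:exist}

The Poisson equation for a wave \eqref{BGK} is
\begin{equation}\label{ode}
-\phi''=R(\phi),\qquad R(a)=\rho_0+\sum_sq_s\int\mu_s\big(\tfrac12v^2+q_sa\big)\,dv,
\end{equation}
and $R\in C^1$ by dominated convergence.

\begin{lemma}\label{lem:shape}
The potential of a solitary wave has no zeros and exactly one critical point. Moreover, $\phi'\in L^1(\R)\cap W^{2,2}(\R)$ and
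\begin{equation}\label{transl}
\int(\phi'')^2\,dx=\sum_sq_s^2\iint\mu_s'(H_s)(\phi')^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\phi$ vanishes at infinity, we have $R(0)=0$ and $\phi'\to0$. Hence $\frac12(\phi')^2=-\int_0^\phi R$. A zero of $\phi$ would be a zero of $\phi'$, which would give $\phi\equiv0$. A solution of \eqref{ode} is symmetric about each of its critical points, so two critical points would make $\phi$ periodic. Thus there is exactly one, and $\phi'\in L^1$. Finally, $|\phi''|\le C|\phi|$ and $-\phi'''=R'(\phi)\phi'$, so $\phi'\in W^{2,2}$. Multiplying the last equation by $\phi'$ and integrating gives \eqref{transl}.
\end{proof}

Let $(X_\tau,V_\tau)$ be the solution of $\dot X=V$, $\dot V=-q\phi'(X)$ which starts at $(x,v)$. By Lemma \ref{lem:shape}, almost every $(x,v)$ lies on an orbit of one of three kinds.
\begin{itemize}
\item If $H<0$, the orbit is periodic (\emph{trapped}).
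\item If $H>b_s$, the orbit is \emph{passing}: $V_\tau\to\operatorname{sgn}(v)\sqrt{2H}$ as $\tau\to\pm\infty$.
\item If $0<H<b_s$, the orbit is \emph{reflected}: $V_{+\infty}=-V_{-\infty}=\pm\sqrt{2H}$. There are two such orbits at each of these energies.
\end{itemize}

For an electron hole, we define the mean velocity $\nu$ of an orbit and the velocity fluctuation $u$ by
\begin{equation}\label{u}
\nu=\operatorname{sgn}(v)\sqrt{2\max\{H,0\}},\qquad u=v-\nu .
\end{equation}
The function $\nu$ is constant along orbits. A direct integration gives $\int u^2\,dv=\frac43(2\phi)^{3/2}$, so $u\in L^2(\R^2)$. The next lemma says that the kinetic energy of the fluctuation always exceeds the energy of the field.

\begin{lemma}\label{lem:key}
Every solitary wave with fixed ions and $\phi>0$ satisfies
\[
\iint\mu(H)\,u^2>\int(\phi')^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $n(x)=\int\mu(H)\,dv$ and $p(x)=\int v^2\mu(H)\,dv$. Their limits at infinity are
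\begin{equation}\label{limits}
1=\int\mu(\nu^2/2)\,d\nu\qquad\text{and}\qquad p_\infty=\int\nu^2\mu(\nu^2/2)\,d\nu .
\end{equation}
We have $\phi''=n-1$ and $p'=-\phi'\int v^2\mu'(H)\,dv=n\phi'$. Therefore $p-p_\infty=\phi+\frac12(\phi')^2$, and
\begin{align*}
J(x)&:=\int\mu(H)u^2\,dv-\tfrac12(\phi')^2+\tfrac12\phi\phi''\\
&\phantom{:}=\int\mu(H)(u^2-v^2)\,dv+p_\infty+\tfrac12\phi\,(1+n).
\end{align*}
For trapped particles $u=v$, so they contribute only through $n$. For passing particles we use $\nu\in\R$ as the variable of integration. With $r=\nu/v\in(0,1)$, we have $dv=r\,d\nu$ and $\phi=\frac12v^2(1-r^2)$. By \eqref{limits}, the total coefficient of $\mu(\nu^2/2)\,d\nu$ in $J$ is
\begin{align*}
(\nu^2-2v\nu)r+\nu^2+\tfrac12\phi(1+r)&=\tfrac14v^2(1-r)\big((1+r)^2-4r^2\big)\\
&=\tfrac14u^2(1+3r).
\end{align*}
Consequently,
\[
J(x)=\frac\phi2\int_{\{H<0\}}\mu(H)\,dv+\frac14\int u^2(1+3r)\,\mu(\nu^2/2)\,d\nu>0 .
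\]
It remains to integrate in $x$ and to use $\int\phi\phi''\,dx=-\int(\phi')^2\,dx$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Let the given state correspond to $\mu_s=a_se^{-H/T_s}$. Take a smooth function $0\le\zeta\le1$ which equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. We multiply the electron profile by $1-\alpha\zeta(H/\delta)$, where $\delta>0$ and $0\le\alpha\le1$. This does not change the background, and it gives
\[
P_\alpha(a):=-\int_0^aR=P_0(a)-\alpha N(a).
\]
Here $P_0>0$ on $(0,\infty)$, $P_0''(0)>0$, and $N(a)=0$ for $|q|a\le\delta$, where $q$ refers to the electrons.

We claim that $P_1(a_1)<0$ for some $a_1>0$. With fixed ions, this holds for every $\delta$, because for $\alpha=1$ the electron density tends to zero as $a\to\infty$. With mobile ions, it holds for small $\delta$. Indeed, the limit $\delta\to0$ removes all trapped electrons, whose density is of order $\sqrt a$. The limit of $P_1(a)$ is therefore $-ca^{3/2}+O(a^2)$ for small $a$.

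Thus the smooth function $N/P_0$ vanishes near $0$ and exceeds $1$ at $a_1$. By Sard's theorem, it attains a regular value $1/\alpha>1$. The first positive zero $a_*>\delta/|q|$ of $P_\alpha$ is then simple. The solution of \eqref{ode} with $\phi(0)=a_*$ and $\phi'(0)=0$ satisfies $(\phi')^2=2P_\alpha(\phi)$ and decays exponentially. Cutting off $\mu_s$ below the range of $H_s$, we obtain a smooth solitary wave.
\end{proof}

\section{Linear equation and spectral analysis}\label{sec:lin}

\subsection{Elimination of the distribution functions}

Fix $k\ge0$. Let $\Z_k$ be the real Hilbert space with the norm
\[
\|\chi\|_{\Z_k}^2=\int\big((\chi')^2+k^2\chi^2\big)\,dx .
\]
For $k>0$, it is $W^{1,2}(\R)$. For $k=0$, it consists of the functions with $\chi'\in L^2(\R)$, taken modulo constants, and all terms below which contain the factor $k$ are absent.

For a function $\chi$ of $x$, we write $\chi_\tau=\chi(X_\tau(x,v))$. The flow preserves $H$ and the measure $dx\,dv$, and it is reversible: $X_\tau(x,-v)=X_{-\tau}(x,v)$. Let $\|\cdot\|_m$ be the norm of $L^2_m=L^2(m(H)\,dx\,dv)$. Since $m(H)$ is comparable with $(1+v^2)^{-2}$ and $\partial_\tau\chi_\tau=V_\tau\chi'(X_\tau)$, we have
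\begin{equation}\label{bounds}
\|\chi_\tau\|_m\le C\|\chi\|_{L^2},\qquad\|\chi_\tau-\chi\|_m\le C|\tau|\,\|\chi'\|_{L^2}.
\end{equation}
For $\lambda>0$, we put $z=\lambda+ikw_1$ and
\[
\Gamma_s(\tau)=\int g_s\,e^{-z\tau}\,d\bw=e^{-\lambda\tau}\int g_s\cos(kw_1\tau)\,d\bw .
\]
The reduced problem is given by the quadratic form
\begin{equation}\label{Q}
\begin{aligned}
Q_{\lambda,k}[\chi]=\|\chi\|_{\Z_k}^2+\sum_sq_s^2\int_0^\infty\!\!\iint\Big(&\tfrac12\Gamma_s'(\tau)\,\mu_s'(H_s)(\chi_\tau-\chi)^2\\
&+k^2\tau\,\Gamma_s(\tau)\,\mu_s(H_s)\chi_\tau\chi\Big)\,d\tau .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:red}
The form \eqref{Q} defines a bounded self-adjoint operator $G(\lambda)$ on $\Z_k$. This operator is norm continuous in $\lambda>0$, and $\|G(\lambda)-I\|\to0$ as $\lambda\to\infty$. If $G(\lambda)$ has a nontrivial kernel, then there is a growing mode with wave number $k$ and rate $\lambda$.
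\end{lemma}

\begin{proof}
By \eqref{bounds}, each term of the sum in \eqref{Q} is bounded by
\[
C\|\chi\|_{\Z_k}^2\int_0^\infty\big(\tau^2|\Gamma'|+\tau|\Gamma|\big)\,d\tau\le C(\lambda^{-2}+k\lambda^{-3})\|\chi\|_{\Z_k}^2 .
\]
The same estimate for the difference of two kernels gives continuity in $\lambda$.

Let $G(\lambda)\chi=0$ with $\chi\ne0$. We solve the first equation in \eqref{lin} along trajectories:
\begin{equation}\label{hhat}
\hat h=q\int_0^\infty e^{-z\tau}\Big(\mu'(H)\,g\,V_{-\tau}\chi'(X_{-\tau})+ik\,\mu(H)\,\partial_{w_1}g\;\chi_{-\tau}\Big)\,d\tau .
\end{equation}
Since $V_{-\tau}\chi'(X_{-\tau})=\partial_\tau(\chi-\chi_{-\tau})$, we may integrate the first term by parts in $\tau$. Integrating the second one by parts in $w_1$, we get
\begin{equation}\label{dens}
\int\hat h\,d\bw=-q\int_0^\infty\Big(\Gamma'\mu'(H)(\chi-\chi_{-\tau})+k^2\tau\,\Gamma\mu(H)\chi_{-\tau}\Big)\,d\tau .
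\end{equation}
For $\zeta\in C_c^\infty(\R)$, invariance of the measure and reversibility give
\begin{gather*}
\iint\mu'(H)(\chi-\chi_{-\tau})\zeta=\frac12\iint\mu'(H)(\chi_\tau-\chi)(\zeta_\tau-\zeta),\\
\iint\mu(H)\chi_{-\tau}\zeta=\iint\mu(H)\chi_\tau\zeta=\iint\mu(H)\chi\zeta_\tau .
\end{gather*}
Hence the equality $\langle G(\lambda)\chi,\zeta\rangle_{\Z_k}=0$ is the weak form of
\[
-\chi''+k^2\chi=\sum_sq_s\int\hat h_s\,d\bv ,
\]
which is the second equation in \eqref{lin}. Its right-hand side belongs to $L^2(\R)$ by \eqref{dens} and \eqref{bounds}. Thus $\chi'$ and $k\chi$ belong to $W^{1,2}(\R)$, and \eqref{hhat} shows that $\hat h_s\in L^2\cap L^\infty$.
\end{proof}

\subsection{The reduced operator at infinity}

\begin{lemma}\label{lem:ess}
Assume \eqref{S} and let $\lambda>0$. If $\|\chi^n\|_{\Z_k}=1$ and $\chi^n\rightharpoonup0$ in $\Z_k$, then $\liminf_nQ_{\lambda,k}[\chi^n]>0$.
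\end{lemma}

\begin{proof}
Let $Q^\infty$ be the form \eqref{Q} with $\phi$ replaced by $0$. We first show that $Q_{\lambda,k}[\chi^n]-Q^\infty[\chi^n]\to0$. The bounds \eqref{bounds} hold for the free flow too, so by dominated convergence it is enough to consider a fixed $\tau>0$. We have
\[
|\chi^n(X_\tau)-\chi^n(x+v\tau)|^2\le|X_\tau-x-v\tau|\le|q|\tau\int_0^\tau|\phi'(X_t)|\,dt .
\]
The left-hand side tends to zero pointwise. The right-hand side is integrable against $m(H)\,dx\,dv$, because $\phi'\in L^1$. We may therefore replace $X_\tau$ by $x+v\tau$.

Next, fix $v\neq0$. The difference $\mu'(H)-\mu'(v^2/2)$ tends to zero as $|x|\to\infty$. The functions $\chi^n(x+v\tau)-\chi^n(x)$ tend to zero locally uniformly in $x$, and their $L^2$-norms are at most $|v|\tau$. Hence
\[
\int|\mu'(H)-\mu'(v^2/2)|\,|\chi^n(x+v\tau)-\chi^n(x)|^2\,dx\to0,
\]
and this integral is dominated by $C\tau^2v^2(1+v^2)^{-2}$. Thus we may replace $\mu'(H)$ by $\mu'(v^2/2)$. For $k>0$, the term with $\mu(H)$ is treated in the same way, since $\chi^n$ is then bounded in $L^2$ and tends to zero locally uniformly.

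The form $Q^\infty$ is given by a Fourier multiplier. Integrations by parts in $\tau$ and in $v$ yield
\[
\int_0^\infty\!\!\int\Gamma'\mu'(\tfrac{v^2}2)(1-\cos\xi v\tau)\,dv\,d\tau=\xi^2\int_0^\infty\!\!\int\tau\,\Gamma\mu(\tfrac{v^2}2)\cos\xi v\tau\,dv\,d\tau .
\]
Hence the multiplier equals $(\xi^2+k^2)\,\varepsilon(\lambda,\xi,k)$. The function $\varepsilon(\lambda,\cdot,k)$ is continuous, has no zeros, and tends to $1$ at infinity. Therefore $Q^\infty[\chi^n]\ge\inf_\xi\varepsilon(\lambda,\xi,k)>0$.
\end{proof}

\subsection{A criterion for instability}

\begin{prop}\label{prop:crit}
Let $k\ge0$ satisfy \eqref{S}. If $Q_{\lambda_0,k}[\chi_0]<0$ for some $\lambda_0>0$ and $\chi_0\in\Z_k$, then there is a growing mode with wave number $k$ and rate $\lambda>\lambda_0$.
\end{prop}

\begin{proof}
Put $\eta(\lambda)=\inf\{Q_{\lambda,k}[\chi]:\|\chi\|_{\Z_k}=1\}$. By Lemma \ref{lem:red}, this function is continuous and tends to $1$ at infinity. Since $\eta(\lambda_0)<0$, it vanishes at some $\lambda>\lambda_0$. Let $\chi^n$ be a minimising sequence for this $\lambda$, converging weakly to $\chi$. Lemma \ref{lem:ess} shows that $\chi\ne0$. Since $G(\lambda)\ge0$, we have
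\[
\|G(\lambda)\chi^n\|_{\Z_k}^2\le\|G(\lambda)\|\,Q_{\lambda,k}[\chi^n]\to0 .
\]
Thus $G(\lambda)\chi=0$, and Lemma \ref{lem:red} gives the growing mode.
\end{proof}

\section{Instability of solitary waves}\label{sec:inst}

In both proofs, the test function is $\phi'$. We expand the square in \eqref{Q} and use $\int_0^\infty\Gamma_s'\,d\tau=-1$. The diagonal terms cancel $\int(\phi'')^2\,dx$ by \eqref{transl}, and we are left with
\begin{equation}\label{Qphi}
\begin{aligned}
Q_{\lambda,k}[\phi']={}&k^2\int(\phi')^2\,dx\\
&+\sum_sq_s^2\int_0^\infty\!\!\iint\big(-\Gamma_s'\,\mu_s'(H_s)+k^2\tau\,\Gamma_s\,\mu_s(H_s)\big)\,\phi'\phi'_\tau\,d\tau ,
\end{aligned}
\end{equation}
where $\phi'_\tau=\phi'(X_\tau)$.

\begin{proof}[Proof of Theorem \ref{thm:refl}]
For $k=0$, we have $\Gamma_s=e^{-\lambda\tau}$. Since $-q\phi'_\tau=\dot V_\tau$, formula \eqref{Qphi} and an integration by parts in $\tau$ give
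\[
\frac1\lambda Q_{\lambda,0}[\phi']=\sum_s\iint\mu_s'(H_s)\,\dot V_0\int_0^\infty\lambda e^{-\lambda\tau}(V_\tau-v)\,d\tau .
\]
The inner integral is bounded by $C(1+|v|)$. As $\lambda\to0$, it tends to $-v$ on trapped orbits and to $V_{+\infty}-v$ on the other orbits. Dominated convergence applies, because $\phi'\in L^1$.

We compute the limit orbit by orbit, using $dx\,dv=dH\,dt$. A trapped orbit contributes $-\oint\dot VV\,dt=0$. Any other orbit contributes
\[
\int\dot V_t\,(V_{+\infty}-V_t)\,dt=\tfrac12(V_{+\infty}-V_{-\infty})^2,
\]
which is $0$ for a passing orbit and $4H$ for a reflected one. Therefore
\[
\lim_{\lambda\to0}\frac1\lambda Q_{\lambda,0}[\phi']=8\sum_s\int_0^{b_s}H\mu_s'(H)\,dH<0,
\]
and Proposition \ref{prop:crit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hole}]
Let $u$ be given by \eqref{u} and put $u_\tau=u(X_\tau,V_\tau)=V_\tau-\nu$. The map $\tau\mapsto u_\tau$ is of class $C^1$ with values in $L^2_m$, and $\partial_\tau u_\tau=\phi'_\tau$. For $a=\mu$ and $a=\mu'$, we define
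\[
K_a(\tau)=\iint a(H)\,u\,u_\tau .
\]
By invariance of the measure, $K_a$ is even, and
\[
K_a'(\tau)=\iint a(H)\,u_{-\tau}\,\phi',\qquad K_a''(\tau)=-\iint a(H)\,\phi'\phi'_\tau .
\]
These three functions are bounded, and $K_a'(0)=0$. Hence, for every smooth function $\kappa$ which decays exponentially together with its derivatives,
\begin{equation}\label{parts}
\int_0^\infty\kappa(\tau)\iint a(H)\,\phi'\phi'_\tau\,d\tau=-\kappa'(0)K_a(0)-\int_0^\infty\kappa''K_a\,d\tau .
\end{equation}

We choose $\lambda=k\sqrt\theta$. Then $\Gamma(\tau)=\Theta(k\tau)$, where
\[
\Theta(t)=e^{-t\sqrt\theta}\int g\cos(w_1t)\,d\bw
\]
does not depend on $k$. The purpose of this choice is that
\[
\Theta''(0)=\theta-\int w_1^2\,g\,d\bw=0 .
\]
We apply \eqref{parts} with $(a,\kappa)=(\mu',-\Gamma')$ and with $(a,\kappa)=(\mu,k^2\tau\Gamma)$. In the first case $\kappa'(0)=0$, so the term $K_{\mu'}(0)$, whose sign is unknown, drops out. In the second case $\kappa'(0)=k^2$. Formula \eqref{Qphi} becomes
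\begin{equation}\label{expand}
\begin{aligned}
\frac1{k^2}Q_{k\sqrt\theta,\,k}[\phi']={}&\int(\phi')^2\,dx-\iint\mu(H)u^2\\
&+\int_0^\infty\Big(\Theta'''(t)K_{\mu'}(t/k)-\big(t\Theta(t)\big)''K_\mu(t/k)\Big)\,dt .
\end{aligned}
\end{equation}

We claim that the last integral tends to zero as $k\to0$. On a trapped orbit, $u_\tau=V_\tau$ is periodic with zero mean. On a passing orbit, $u_\tau\to0$. Thus the averages $T^{-1}\int_0^Tu_\tau\,d\tau$ tend to zero almost everywhere as $T\to\infty$. They are bounded in $L^2_m$, so they also tend to zero weakly. It follows that $T^{-1}\int_0^TK_a\,d\tau\to0$. Consequently, $\int_0^\infty\zeta(t)K_a(t/k)\,dt\to0$ when $\zeta$ is the indicator function of a bounded interval. Since $K_a$ is bounded, the same holds for every $\zeta\in L^1(0,\infty)$, and the claim follows.

By \eqref{expand} and Lemma \ref{lem:key},
\[
\lim_{k\to0}\frac1{k^2}Q_{k\sqrt\theta,\,k}[\phi']=\int(\phi')^2\,dx-\iint\mu(H)u^2<0 .
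\]
For every small $k>0$, Proposition \ref{prop:crit} now gives a growing mode with rate $\lambda>k\sqrt\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Condition \eqref{S} holds by Remark \ref{rem:S}, and $\mu_s'<0$ on $(0,\infty)$. With mobile ions, one of the two species has $b_s>0$, so \eqref{drag} holds and Theorem \ref{thm:refl} applies. With fixed ions, $\phi<0$ would give $\phi''=\int\mu(v^2/2-\phi)\,dv-1<0$ on $\R$, which is impossible for a bounded function. Hence $\phi>0$ by Lemma \ref{lem:shape}, and Theorem \ref{thm:hole} applies. The nonlinear statement follows from Theorem \ref{thm:nonlin}, with $k=0$ and $k=2\pi/\ell$, respectively.
\end{proof}

\appendix
\section{Linearisation principle}

We prove Theorem \ref{thm:nonlin} by a bootstrap argument of the type used in \cite{GS95}. As in \cite{SS}, we work with the growth bound of the linear flow, so no dominant eigenvalue is needed. Derivatives of a perturbation may grow faster than the unstable mode. This difficulty was overcome for periodic waves in \cite{L05}. Here we handle it by the interpolation estimate \eqref{interp}.

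Let $\Y$ be the subspace of $\X$ in which also $\langle\bv\rangle^4\nabla_{\bx,\bv}h_s\in L^4$, with the natural norm. Since $d\le3$, the $L^4(\Omega)$-norms of the charge density and of the current $\pmb j=\sum_sq_s\int\bv h_s\,d\bv$ are bounded by $C\sum_s\|\langle\bv\rangle^4h_s\|_{L^4}$. Elliptic estimates and the Sobolev embedding give
\[
\|\bE[h]\|_{L^\infty}\le C\|\bE[h]\|_{W^{1,4}}\le C\|h\|_{\X},\qquad\|\bE[h]\|_{W^{2,4}}\le C\|h\|_{\Y}.
\]
For $\bb\in W^{1,4}(\Omega)^d$, the family $B\bb=(-q_s\bb\cdot\nabla_{\bv}F_s)$ has zero density and satisfies $\|B\bb\|_{\Y}\le C\|\bb\|_{W^{1,4}}$. Hence $Mh=B\bE[h]$ defines a bounded operator $M:\X\to\Y$. The perturbation $h=f-F$ solves
\begin{equation}\label{pert}
\partial_th_s+\bv\cdot\nabla_{\bx}h_s+q_s\big(\bE[h]-\nabla\phi\big)\cdot\nabla_{\bv}h_s=(Mh)_s .
\end{equation}

The Cauchy theory is the classical one, cf.\ \cite[Ch.~4]{Gla}. Data of the form \eqref{kick} give $h(0)\in\Y$. The usual iteration on the field is bounded in $\Y$ and contracts in $\X$ for a short time. The solution continues as long as $\|h\|_{\X}$ stays bounded. Indeed, the field is then bounded, so on bounded time intervals the functions $f_s$ keep their uniform decay in $\bv$ and have bounded densities. Thus $\|\nabla\bE[h]\|_{L^\infty}\le C\log(2+\|h\|_{\Y})$, and Gronwall's lemma bounds $\|h\|_{\Y}$.

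Given a solution, let $\widetilde T(t,t')$ be the propagator of the transport operator on the left-hand side of \eqref{pert}. Let $T(t)$ be the group obtained by omitting $\bE[h]$. Both flows preserve the Lebesgue measure. If $\int\|\bE[h]\|_{L^\infty}\,dt\le1$, they change $\langle\bv\rangle$ only by a bounded factor. By the continuity equation, the field of a transported family has the time derivative $-\nabla\Delta^{-1}\operatorname{div}\pmb j$, and $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^4(\Omega)$. Since $\phi''$ is bounded, there is $\Lambda>0$ such that, for $t\ge t'\ge0$,
\begin{equation}\label{Tb}
\begin{gathered}
\|\widetilde T(t,t')\|_{\X\to\X}+\|T(t-t')\|_{\X\to\X}\le C(1+t-t'),\\
\|T(t)\|_{\Y\to\Y}\le Ce^{\Lambda t}.
\end{gathered}
\end{equation}
The linearised system \eqref{lin} generates a strongly continuous group $S(t)$ on $\X$, namely the perturbation of $T(t)$ by $M$. Let $\omega$ be its growth bound.

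\begin{proof}[Proof of Theorem \ref{thm:nonlin}]
By \eqref{hhat}, the real and imaginary parts of the growing mode belong to $\X$, and $S(t)$ multiplies them by $e^{\lambda t}$. Hence $\omega>0$. We fix $\gamma\in(0,1)$ with $\gamma\Lambda<\omega/2$, and then $\beta$ with $\omega/(1+\gamma)<\beta<\omega$. In particular, $\gamma\Lambda<\beta$.

\emph{Step 1. Choice of the data.} There is $\bb\in W^{1,4}(\Omega)^d$ such that, for $U(t)=S(t)B\bb$, the function $e^{-\beta t}\|U(t)\|_{\X}$ is unbounded on $[0,\infty)$. Otherwise the uniform boundedness principle would give $\|S(t)M\|_{\X\to\X}\le Ce^{\beta t}$. The formula
\[
S(t)=T(t)+\int_0^tS(t-t')MT(t')\,dt'
\]
would then imply $\omega\le\beta$.

For large $n$, let $t_n\ge1$ be the first time at which $e^{-\beta t}\|U(t)\|_{\X}=n$. Let $\alpha>0$ be a small number, to be fixed independently of $n$, and put
\[
\delta_n=\alpha/\|U(t_n)\|_{\X},\qquad A(t)=\alpha e^{\beta(t-t_n)}.
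\]
Then $\delta_n=A(0)/n$. Hence $\delta_n\to0$, $t_n\le\beta^{-1}|\log\delta_n|$, and
\begin{equation}\label{record}
\|\delta_nU(t)\|_{\X}\le A(t)\quad\text{for }0\le t\le t_n,\qquad\|\delta_nU(t_n)\|_{\X}=\alpha .
\end{equation}
By Taylor's formula, $h=f^n-F$ satisfies $\|h(0)-\delta_nB\bb\|_{\X}\le C\delta_n^2$. The constants below do not depend on $n$ or $\alpha$.

\emph{Step 2. Comparison with the linear solution.} We work on the maximal interval in $[0,t_n]$, starting at $0$, on which $\|h(t)\|_{\X}\le2A(t)$. For small $\alpha$, the bounds \eqref{Tb} hold there. For $Y\in\Y$, we have
\[
\widetilde T(t,t')Y-T(t-t')Y=-\int_{t'}^t\widetilde T(t,\tau)\Big(q\,\bE[h(\tau)]\cdot\nabla_{\bv}T(\tau-t')Y\Big)\,d\tau .
\]
The family in brackets has zero density, so the $\X$-norm of this difference is at most $CA(t)e^{\Lambda(t-t')}\|Y\|_{\Y}$. By \eqref{Tb}, it is also at most $C(1+t-t')\|Y\|_{\Y}$. A weighted geometric mean of the two bounds gives
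\begin{equation}\label{interp}
\|\widetilde T(t,t')-T(t-t')\|_{\Y\to\X}\le CA(t)^\gamma e^{\gamma\Lambda(t-t')}(1+t-t').
\end{equation}
Equation \eqref{pert} reads $h(t)=\widetilde T(t,0)h(0)+\int_0^t\widetilde T(t,t')Mh(t')\,dt'$. We replace $\widetilde T$ by $T$, using \eqref{interp}, the bound $\|Mh(t')\|_{\Y}\le CA(t)e^{-\beta(t-t')}$ and the inequality $\gamma\Lambda<\beta$. We obtain
\[
h(t)=\delta_nT(t)B\bb+\int_0^tT(t-t')Mh(t')\,dt'+\mathcal R(t),\qquad\|\mathcal R(t)\|_{\X}\le CA(t)^{1+\gamma}.
\]
The solution of this linear Volterra equation is
\[
h(t)=\delta_nU(t)+\mathcal R(t)+\int_0^tS(t-t')M\mathcal R(t')\,dt' .
\]
Since $(1+\gamma)\beta>\omega$, it follows that
\begin{equation}\label{close}
\|h(t)-\delta_nU(t)\|_{\X}\le CA(t)^{1+\gamma}.
\end{equation}
For small $\alpha$, estimates \eqref{record} and \eqref{close} give $\|h(t)\|_{\X}\le\frac32A(t)$. Hence the solution exists on $[0,t_n]$, and \eqref{close} holds on this whole interval.

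\emph{Step 3. Translations.} The family $\partial_xF\in\X$ is a stationary solution of \eqref{lin}, so it is annihilated by the bounded operator $I-S(-1)$. By \eqref{record},
\[
\|(I-S(-1))\,\delta_nU(t_n)\|_{\X}\ge(1-e^{-\beta})\alpha .
\]
Therefore the distance from $\delta_nU(t_n)$ to the line $\R\,\partial_xF$ is at least $c_1\alpha$, with a constant $c_1\in(0,1)$.

Put $D_\sigma=F(\cdot+\sigma,\cdot)-F$. We have $D_\sigma=\sigma\partial_xF+o(\sigma)$ in $\X$ as $\sigma\to0$, and
\[
\|D_\sigma\|_{\X}\ge c\|\phi'(\cdot+\sigma)-\phi'\|_{L^4(\R)}\ge c\min\{|\sigma|,1\}.
\]
If $\|h(t_n)-D_\sigma\|_{\X}\le\alpha$, then $\|D_\sigma\|_{\X}\le3\alpha$, and so $|\sigma|\le C\alpha$. In this case \eqref{close} yields
\[
\|h(t_n)-D_\sigma\|_{\X}\ge c_1\alpha-C\alpha^{1+\gamma}-o(\alpha),
\]
uniformly in $n$. We fix $\alpha$ so small that the right-hand side is at least $c_1\alpha/2$. The theorem follows with $\epsilon_0=c_1\alpha/2$.
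\end{proof}

\end{document}
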